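# Analytic continuation of saddle connections and generic chaos in ABC flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Arnold–Beltrami–Childress flow has a horseshoe, and hence positive topological entropy, for an open and dense set of parameters $(A,B,C)\in\mathbb R^3$. No parameter is assumed to be small, and stagnation points are allowed. The horseshoes come from resonances of high order around an elliptic spiral orbit. Instead of measuring the splitting of their separatrices, we continue a hypothetical saddle connection through complex parameters to a limit in which the flow becomes a pendulum whose gravity is periodically reversed. The poles of that pendulum rule out all connections.

**Key words.** ABC flows · Topological entropy · Ballistic spiral orbits · Splitting of separatrices · Analytic continuation

## 1. Introduction

This paper is about the streamlines of the Arnold–Beltrami–Childress (ABC) vector field
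$$\dot x=A\sin z+C\cos y,\qquad \dot y=B\sin x+A\cos z,\qquad \dot z=C\sin y+B\cos x \tag{1.1}$$
on $(\mathbb R/2\pi\mathbb Z)^3$. Arnold [2] proposed these steady Euler flows as candidates for complicated streamlines. They are integrable when $ABC=0$. Since the experiments of Hénon [15] and of Dombre, Frisch, Greene, Hénon, Mehr and Soward [8], they have been expected to be chaotic otherwise.

The proofs of chaos that we know of use Melnikov's method and require a small parameter [16, 25, 26]. First integrals have also been excluded in cases where two parameters are equal [18, 27], and near certain periodic orbits [20], but this does not imply positive entropy. Zehnder's theorem on homoclinic orbits near elliptic points [24] needs an infinite-dimensional space of perturbations, and the results on random Beltrami fields on the torus [10] need high frequencies. Contact-topological results such as [6] require a field without zeros, whereas (1.1) has zeros whenever $A^2,B^2,C^2$ satisfy the triangle inequalities [8].

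Closer to our starting point is the work on *ballistic spiral orbits*, along which one coordinate grows linearly and the other two stay bounded. They were constructed for small $A$ in [19] and for $A=B=C$ in [23]. Breden and Lessard [4] validated eleven of them by a computer-assisted fixed point argument. We construct such an orbit for all parameters and look for chaos next to it.

By a *horseshoe* we mean a hyperbolic set on which the flow is a suspension of a transitive subshift of finite type with positive entropy.

**Theorem 1.1.** *For $(A,B,C)$ in an open and dense subset of $\mathbb R^3$, the flow (1.1) has a horseshoe made of ballistic spiral orbits. In particular it has transverse homoclinic orbits and positive topological entropy.*

This follows from a version of Zehnder's theorem that holds inside the ABC family.

**Theorem 1.2.** *For $(A,B,C)$ in a residual subset of $\mathbb R^3$, the flow (1.1) has an elliptic periodic spiral orbit, every neighbourhood of which contains a horseshoe.*

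These theorems do not decide any individual case such as $A=B=C$, and we do not prove that the exceptional set has measure zero.

The splitting behind these horseshoes is exponentially small. Such a splitting is usually established by showing that a Stokes constant is nonzero [13], sometimes with a computer [3]. We use only analytic dependence on parameters, an idea exploited in other problems in [12, 22]. No step needs a computer.

Section 2 rewrites the equations, and Section 3 sets up the continuation of connections. Section 4 describes the spiral orbit, and Section 5 its resonant normal form. Section 6 studies the limiting pendulum. The theorems are proved in Section 7. The explicit bounds needed in Section 4 are derived in the Appendix.

## 2. Reformulations of the ABC equations

Translations by $\pi$ change the signs of $A,B,C$ independently, and cyclic permutations of the coordinates permute the parameters. Replacing $y$ by $y+\pi/2$ gives
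$$\dot x=A\sin z-C\sin y,\qquad \dot y=A\cos z+B\sin x,\qquad \dot z=H:=B\cos x+C\cos y. \tag{2.1}$$
The map $(x,y,z)\mapsto(y,-x,z+\pi/2)$ exchanges $B$ and $C$. The *reversor* $(x,y,z)\mapsto(x,-y,-z)$ reverses time. Multiplying all parameters by a constant does not change the orbits. It is therefore enough to treat $0<A\le C\le B$ with $B+C=1$.

Where $H\ne0$ we can use $z$ as time, as in [19, 25]:
$$H\frac{dx}{dz}=A\sin z-C\sin y,\qquad H\frac{dy}{dz}=A\cos z+B\sin x. \tag{2.2}$$
This system is Hamiltonian for the area form $H\,dx\wedge dy$, with
$$\mathcal H=-H+A(x\cos z-y\sin z).$$

We allow complex variables and parameters. Orbits are then leaves of a holomorphic foliation, and the germ of the return map along a closed path in a leaf depends only on the homotopy class of the path. Since the field equals its curl, return maps preserve the circulation along closed curves.

## 3. General framework for the continuation of connections

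Fix $\kappa>0$. On $\{|\operatorname{Im}\theta|<\kappa,\ |v|<3\}$ consider
$$\frac{d\theta}{dT}=v+R_1(\theta,v,T),\qquad \frac{dv}{dT}=\sin\theta+R_2(\theta,v,T). \tag{3.1}$$
Here $R$ is holomorphic in $(\theta,v)$, $2\pi$-periodic in $\theta$, and periodic and piecewise continuous in $T\in\mathbb R$. The next lemma is standard (compare [11]).

**Lemma 3.1.** *If $\sup|R|$ is below a constant depending only on $\kappa$, then (3.1) has a unique solution staying near $(0,0)$, and it is periodic and hyperbolic. Follow its unstable manifold from $\theta=0$, and its stable manifold from $\theta=2\pi$, along the separatrix $v=2\sin(\theta/2)$. At $T=0$ they are graphs $v^u(\theta)$ and $v^s(\theta)$ over a fixed complex neighbourhood of $\pi$. The function $\Delta=v^u-v^s$ is holomorphic in $\theta$ and in $R$, for the sup norm.*

*Proof.* Let $\gamma$ be the separatrix solution with $\theta(0)=\pi$. Its variational equation has an exponential dichotomy on $(-\infty,0]$. The bounded solutions are the multiples of $\gamma'$, whose first component at $0$ is $2$. So the linearized problem with prescribed $\theta(0)$ is invertible in $L^\infty(-\infty,0]$, and the holomorphic implicit function theorem gives $v^u$. The same argument gives $v^s$ on $[0,\infty)$, and the periodic solution on $\mathbb R$. Hyperbolicity follows from the persistence of dichotomies. ∎

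A *chart* is a system of coordinates, holomorphic in the parameters, in which our equations take the form (3.1) with $R$ this small. Charts will arise in two ways.

First, suppose that in action-angle variables
$$\mathcal H=N(I)+b(I)\cos\theta+\dots,\qquad \theta=q\varphi-pz,\qquad N'(I_*)=p/q, \tag{3.2}$$
with $p,q$ coprime. Evaluate $b$ and $\tau=N''$ at $I_*$, take $\varphi$ as time, and set
$$I=I_*+v\sqrt{b/\tau},\qquad T=\delta\varphi,\qquad \delta=(q^2/p)\sqrt{\tau b}.$$
The leading terms are then those of (3.1). We need $\delta>0$, and we may replace $\theta$ by $\theta+\pi$ to change the sign of $b$.

Second, consider a map $\mathrm{id}+\delta V$, where $\delta>0$ is small and $V$ is close to $(v,\sin\theta)$. It is the period map of the field $V\circ(\mathrm{id}+TV)^{-1}$, $0\le T<\delta$, which has the form (3.1).

In both cases a factor close to $1$ in $\delta$ can be absorbed in $R$. So $\delta$ may be kept locally constant as the parameters vary, and $\Delta$ is holomorphic in the parameters.

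**Definition 3.2.** A chart is *unsplit* if $\Delta\equiv0$ for all parameters in a complex neighbourhood of the given one.

**Lemma 3.3.** *In a continuous family of charts along a path of parameters, if one chart is unsplit then all are. If two charts differ by a change of variables close to the identity and one is unsplit, so is the other.*

*Proof.* The identity $\Delta\equiv0$ says that two germs of invariant complex surfaces coincide, so it does not depend on the section used. By the uniqueness in Lemma 3.1, nearby charts describe the same periodic leaf and the same surfaces. This gives the second claim, and the first follows from the identity theorem. ∎

**Lemma 3.4.** *If a chart of type (3.2) is real, $\delta$ is small and $\Delta\not\equiv0$, then its domain contains a horseshoe.*

*Proof.* Choose integers with $mp-nq=1$. The section $m\varphi-nz\equiv0$ is an annulus with coordinates $(\theta,v)$. Its return map is close to the identity and has the periodic orbit as a hyperbolic fixed point. The two invariant curves are distinct analytic graphs near $\theta=\pi$.

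Join them by a vertical segment to form a closed curve. The circulations along this curve and along its image differ by the signed flux between the two graphs over a fundamental domain. That flux is therefore zero, so the graphs cross topologically.

By Burns and Weiss [5], a topological homoclinic crossing produces a compact invariant set of positive entropy near the homoclinic loop. By Katok's theorem for smooth surface diffeomorphisms [17, Theorem S.5.9], every neighbourhood of such a set contains a horseshoe. ∎

## 4. The spiral orbit and its rotation number

We parametrize the orbit by its amplitudes and solve for $A,B,C$. For complex $a,d$ put
$$X=a(1+d)/2,\qquad Y=a(1-d)/2.$$
For $\frac12\le\lambda\le1$, let $\mathcal D_\lambda$ be the set where
$$|X|^2+|Y|^2\le0.307\lambda,\quad |X^2-Y^2|\le0.245\lambda,\quad |d|\le\frac1{2\lambda},\quad |1-d^2|\le\frac54 .$$
Let $\mathcal T$ be the real triangle $0\le d\le1$, $0\le a\le0.7(1-d)$. Since $|X|^2+|Y|^2=|a|^2(1+|d|^2)/2$ and $X^2-Y^2=a^2d$,
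$$(a,d)\in\mathcal T\ \Longrightarrow\ (\sqrt{1.25}\,a,\,d)\in\mathcal D_{1/(1+d)}. \tag{4.1}$$

**Proposition 4.1.** *For $(a,d)$ in a neighbourhood of $\mathcal D_\lambda$ there are numbers $A,B,C$ with $B+C=1$, and a reversible $2\pi$-periodic solution $\Gamma$ of (2.2) on which $|H-1|<0.14$. They are holomorphic in $(a,d)$, independent of $\lambda$, and real for real $(a,d)$. Moreover:*

1. *$A=a(1-BC)+O(a^3)$, $B=(1+d)/2+O(a^2)$, and $\Gamma$ is $x=y=0$ when $a=0$. Changing $d$ to $-d$ exchanges $B$ and $C$.*
2. *The Floquet exponents of $\Gamma$ are $\pm i\alpha$, where*
$$\alpha=\tfrac12\sqrt{1-d^2}\,\exp\left(-a^2/8+E(a,d)\right),\qquad |E|\le0.063\ \text{ on }\mathcal D_\lambda.$$
*The function $E$ is even in $a$ and in $d$, and $E=O(a^4)$.*
3. *Every triple with $0<A\le C\le B$ and $B+C=1$ comes from a point of $\mathcal T$.*

The proof is in the Appendix. It also shows that $\alpha$ is real on $\mathcal T$. The explicit bound has the following purpose: every level curve of $\alpha$ can be followed to $A=0$.

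**Proposition 4.2.** *Let $(a_1,d_1)$ be an interior point of $\mathcal T$. The equation $\alpha(a,d)=\alpha(a_1,d_1)$ has a simple root $d^2(a)$, holomorphic near $[0,a_1]$, with $d^2(a_1)=d_1^2$.*

*Proof.* Write $1-d^2=(1-d_1^2)(1+t)$ with $|t|\le\frac14$, and let $\lambda=1/(1+d_1)$. Then
$$|d|^2\le(1+3d_1^2)/4\le1/(4\lambda^2).$$
As $a_1\le0.7\lambda$ and $\lambda^2+\frac14\le\frac54\lambda$, we have $(a,d)\in\mathcal D_\lambda$ for $|a|\le a_1$. The equation reads
$$\tfrac12\log(1+t)+\left[(a_1^2-a^2)/8+E(a,d)-E(a_1,d_1)\right]=0.$$

Let $a^2=sa_1^2$ with $0\le s\le1$. The Schwarz lemma gives $|E(a,d)|\le0.063s^2$. With (4.1) it also gives $|E(a_1,d_1)|\le0.64\cdot0.063$. So the bracket has modulus at most
$$0.06125(1-s)+0.063s^2+0.0404<0.104.$$
On $|t|=\frac14$ the first term has modulus at least $\frac12\log\frac54>0.111$. By Rouché's theorem there is exactly one root. It is simple, hence analytic in $a$. ∎

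## 5. The resonant normal forms

Call a fraction $p/q$ *admissible* if $p$ is an odd prime, $q>p$ is odd, and $p\nmid q$. These fractions are dense in $(0,1)$. We fix one from now on.

### 5.1 Averaging

Call a power series in $A$ *graded* if the coefficient of $A^j$, for $j\geq1$, is a trigonometric polynomial in $z$ of degree at most $j$.

**Lemma 5.1.** *There are symplectic coordinates, holomorphic in the parameters and $2\pi$-periodic in $z$, with the following properties.*

*(a) Near a nonconstant, reversible, complex periodic solution of (2.2) with $A=0$ and frequency $p/q$, a graded change of action-angle variables gives*
$$\mathcal H=N(I;A)+A^p\,\hat b(I)\cos(q\varphi-pz)+O(A^{p+1}). \tag{5.1}$$

*(b) Near $\Gamma$, and near a parameter at which $\alpha=p/q$ and either $A\neq0$ or $a=0$, we have, with $\zeta_\pm=\sqrt I\,e^{\pm i\varphi}$,*
$$\mathcal H=N(I)+A^p\left[\beta\left(\zeta_+^qe^{-ipz}+\zeta_-^qe^{ipz}\right)+O(|\zeta|^{q+1})\right],\qquad N=\alpha I+\tfrac\tau2I^2+\dots \tag{5.2}$$
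*The remainder is uniform, also near $a=0$.*

*Proof.* For $A=0$ the system has one degree of freedom. So it has holomorphic action-angle variables near the periodic solution, and a convergent Birkhoff normal form $N_0(I)$ near the origin.

Average successively at the orders $A^j$, $j<p$. The divisors are $mN_0'+l$ with $|l|<p$ and $(m,l)\ne0$. They are bounded away from zero when $N_0'$ is close to $p/q$, and the steps preserve the grading. We obtain $N(I;A)+O(A^p)$.

In case (a), one more step leaves only the harmonics $0$ and $\pm(q,-p)$.

In case (b) near $a=0$, we next centre the coordinates at $\Gamma$, make the Floquet reduction, and take Birkhoff steps up to degree $q$. All these changes are $\mathrm{id}+O(A^p)$, which gives (5.2). Where $A\ne0$, (5.2) is the usual Birkhoff normal form.

Every step can be chosen to commute with the reversor, which acts by $(\varphi,z)\mapsto(-\varphi,-z)$. Hence the two resonant coefficients are equal. ∎

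### 5.2 Nonvanishing of the coefficients

**Proposition 5.2.** *At a parameter with $a=0$ and $\alpha=p/q$, we have $\tau\ne0$ and $\beta\ne0$.*

*Proof.* Here $A=0$, $B+C=1$ and $BC=\alpha^2$.

*The twist.* On $H=h$, the sum $u=x+y$ satisfies $\dot u^2+2\alpha^2(1-\cos u)=1-h^2$. The period of this pendulum is
$$\frac{2\pi}{\alpha}\left(1+\frac{1-h^2}{16\alpha^2}+\dots\right).$$
The period in $z$ is $h$ times this. Its logarithmic derivative at $h=1$ is $1-1/(8\alpha^2)$, which is nonzero because $\alpha$ is rational.

*Reduction to a formal problem.* The terms $A^je^{-ijz}$ in Lemma 5.1 are unaffected if we delete the terms $Ae^{iz}$ from the equations. Do so, and put $w=Ae^{-iz}/2$. Suppose that $\beta=0$. Then $\zeta_-=0$, $\zeta_+=\zeta\propto e^{i\alpha z}$ solves the normalized equations modulo the ideal $(w^{p+1},w^p\zeta^q)$.

Return to the variables $\eta=-i\sin y$ and $v=(w+B\sin x)/\alpha$. We obtain a power series $Z=(\eta,v)=\sum Z_n(\zeta)w^n$ which satisfies, modulo that ideal,
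$$(w\partial_w-\alpha\zeta\partial_\zeta)Z=\alpha F(Z,w),\qquad F=\frac{\left(c_2v,\ c_1\eta+c_2w/B\right)}{Bc_1+Cc_2}. \tag{5.3}$$
Here $c_1=\sqrt{1-(\alpha v-w)^2/B^2}$ and $c_2=\sqrt{1+\eta^2}$. Scale $\zeta$ so that $\eta_0=4\zeta+\dots$. The coefficients of $Z_0,\dots,Z_{p-1}$ are nonresonant, so they are uniquely determined and lie in $\mathbb Q(B)$.

*Reduction modulo $p$.* Since $q$ is odd, $q^2-4p^2$ is not a square, and $B(1-B)=\alpha^2$ is irreducible. By Hensel's lemma we can embed $\mathbb Q(B)$ in $\mathbb Q_p$ with $B\equiv1$ and $C\equiv0$ modulo $p$. Then $F$ has coefficients in $\mathbb Z_p$.

The term $Z_0$ is explicit. With $k=C/B$,
$$\eta_0=2S\sqrt{1+S^2},\quad v_0=-2S\sqrt{1-kS^2},\quad S=\frac{2\zeta}{\sqrt{1-2(1-k)\zeta^2+(1+k)^2\zeta^4}}.$$
Indeed $H=1$ on this curve, and $\zeta S_\zeta=S\sqrt{(1+S^2)(1-kS^2)}$. Thus $Z_0$ is $p$-integral, and
$$\eta_0\equiv\frac{4\zeta(1+\zeta^2)}{(1-\zeta^2)^2}=4\sum_{m\text{ odd}}m\zeta^m \pmod p.$$
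For $0<n<p$, the matrices $n-\alpha m-\alpha D_ZF(0,0)$ are invertible over $\mathbb Z_p$. The right side of (5.3) is divisible by $p$, so induction gives $Z_n\equiv0$.

*The obstruction.* At order $w^p$, equation (5.3) becomes
$$(q-\zeta\partial_\zeta)Z_p=D_ZF(Z_0,0)Z_p+\Sigma\pmod{\zeta^q},$$
where $\Sigma$ is $p$-integral and congruent to the coefficient of $w^p$ in $F(Z_0,w)$. Modulo $p$ we have $c_1\equiv\sqrt{1-w^2}$. Hence
$$\Sigma\equiv(0,\ u_pc_2),\qquad u_p=2^{1-p}\binom{p-1}{(p-1)/2}\not\equiv0 .$$

The field $F(\cdot,0)$ preserves the density $\rho=H/(c_1c_2)$. Evaluating $\rho$ and $F$ at $(Z_0,0)$, where $F=O(\zeta)$, we get
$$(q-\zeta\partial_\zeta)\left[\rho\det(F,Z_p)\right]=\rho\det(F,\Sigma)\pmod{\zeta^{q+1}}.$$
The coefficient of $\zeta^q$ on the left is zero. The right side is congruent to $u_pc_2v_0=-u_p\zeta\partial_\zeta\eta_0$. Its coefficient of $\zeta^q$ is therefore congruent to $-4q^2u_p\not\equiv0$, a contradiction. ∎

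## 6. The limit map

Let $\Phi_g^t$ be the flow of the pendulum $\dot z=P$, $\dot P=g\sin z$ on $\mathcal M=(\mathbb C/2\pi\mathbb Z)\times\mathbb C$. Let $G$ be $\Phi^1_g$ followed by $z\mapsto z+\pi$, so that $G^2=\Phi^1_{-g}\circ\Phi^1_g$.

Along solutions, $e^{iz}$ and $P$ are elliptic functions of $t$ or degenerations of these. So $G$ is holomorphic and injective off the analytic set $\mathcal P$ of initial conditions with a pole at $t=1$, and it tends to infinity near $\mathcal P$. Its inverse has the same properties.

### 6.1 The resonant coefficient

Consider a family of maps, graded in $g$, equal to $(z+\omega(P),P)$ at $g=0$. Suppose $\omega(P_*)=2\pi q/p$ and $\omega'(P_*)\ne0$. Removing the harmonics $0<|l|<p$ order by order, with divisors $e^{il\omega}-1$, gives a normal form
$$(z,P)\mapsto\left(z+\Omega(P,g)+O(g^p),\ \ \Xi(P,g)+g^p(b_+e^{ipz}+b_-e^{-ipz})+O(g^{p+1})\right). \tag{6.1}$$
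This finite procedure is continuous under uniform convergence of the family.

The same divisors show that a graded conjugacy between two normal forms, equal to the identity at $g=0$, has the form
$$(z,P)\mapsto(z+f_1(P,g),\ P+f_2(P,g))+O(g^p),\qquad f_j=O(g). \tag{6.2}$$
So the numbers $b_\pm=b_\pm(P_*)$, and the property $\Xi\equiv P$, do not depend on the choices.

**Proposition 6.1.** *For $G^2$ and $P_*=\pi q/p$ we have $b_+\ne0$.*

*Proof.* Only the terms $g^je^{ijz}$ matter. With $w=ge^{iz}/2$ and $Q=iP$, we may therefore replace $G$ by the time-one map of $\dot w=Qw$, $\dot Q=w$, followed by $w\mapsto-w$. At $(0,iP_*)$ the multiplier in $w$ is $\mu=-e^{i\pi q/p}$, a primitive $p$-th root of unity.

The number $b_+$ vanishes exactly when there is a curve through this point, transverse to $w=0$, that is invariant modulo $w^{p+1}$. The obstruction for $G^2$ is twice the obstruction for $G$.

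Introduce coordinates $(W,k)$ by
$$Q=k\frac{1+W}{1-W},\qquad w=\frac{2k^2W}{(1-W)^2}.$$
The flow becomes $W\mapsto e^kW$. The sign change becomes
$$\tilde k^2=k^2\left(1+\frac{8W}{(1-W)^2}\right),\qquad \frac{\tilde k^2\tilde W}{(1-\tilde W)^2}=-\frac{k^2W}{(1-W)^2}.$$
Put $\epsilon=1/(iP_*)$, $k=1/\epsilon+n$ and $W=\epsilon Z/4$. The Taylor coefficients of the map in $(Z,n)$ then lie in $\mathbb Q(\mu)[\epsilon]$, and its linear part does not depend on $\epsilon$. So the obstruction is a polynomial in $\epsilon$ with algebraic coefficients.

At $\epsilon=0$ we find the semistandard map $\tilde Z=\mu e^nZ$, $\tilde n=n-\tilde Z$, whose series has a well-known positivity property [7, 14]. A curve $Z=\zeta e^{f(\zeta)}$, with $f=\sum_{j\ge1}f_j\zeta^j$, on which this map acts by $\zeta\mapsto\mu\zeta$ must satisfy
$$|1-\mu^j|^2f_j=[\zeta^{j-1}]\,e^{f}.$$
Thus $f_j>0$ for $j<p$. For $j=p$ the left side vanishes and the right side is positive. The polynomial is therefore nonzero, and it cannot vanish at the transcendental number $\epsilon=p/(i\pi q)$. ∎

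### 6.2 Absence of connections

Ushiki [21] proved that automorphisms of $\mathbb C^2$ have no saddle connections. We adapt his argument to the map $G$, which has poles.

**Proposition 6.2.** *Let $g\ne0$ and $N\ge1$. The unstable curve of a hyperbolic fixed point of $G^N$ has no germ in common with the stable curve of a hyperbolic fixed point of $G^N$.*

*Proof. Step 1: poles produce further poles.* Let $\gamma$ be a holomorphic curve, not contained in $\mathcal P$, with $\gamma(t_0)\in\mathcal P$. We claim that $G\gamma(t)\in\mathcal P$ for some $t\ne t_0$ arbitrarily close to $t_0$.

Write $G\gamma(t)=(z,P)$. Then $s(t)=1/P$ is holomorphic, nonconstant, and vanishes at $t_0$. The energy before the shift by $\pi$ is bounded, so $g\cos z=P^2/2+O(1)$. By symmetry assume $e^{iz}\to\infty$.

Rescale time by $s$, and put $\hat P=sP$ and $W=gs^2e^{iz}/2$. The pendulum becomes
$$W'=i\hat PW,\qquad \hat P'=-i\left(W-\frac{g^2s^4}{4W}\right),$$
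with initial data tending to $(\frac12,1)$. For $s=0$ we have $\hat P'=-i(1-\hat P^2/2)$, so the solution has a pole and a nonzero period. The pole persists, and so does the period, by conservation of energy. They give holomorphic functions $T_0(t)$ and $T_1(t)$ with $T_1(t_0)\ne0$.

Hence $G\gamma(t)\in\mathcal P$ whenever $sT_1/(1-sT_0)=1/m$ for an integer $m$. For large $m$, the open mapping theorem provides such $t$ near $t_0$.

*Step 2: the unstable curve is unbounded.* Parametrize the local unstable curve so that $G^N\psi^u(t)=\psi^u(\Lambda t)$, with $|\Lambda|>1$, and extend $\psi^u$ by this equation. Each application of $G$ removes a discrete subset from a connected domain containing $0$. So $\psi^u$ is an injective immersion of $\Omega^u=\mathbb C\setminus K^u$, where $K^u$ is closed and countable. Define $\psi^s$ on $\Omega^s$ in the same way.

We claim that $\psi^u$ is unbounded in every neighbourhood of $\infty$. If $K^u=\emptyset$, this is Liouville's theorem. Otherwise $G^j\psi^u(t_0)\in\mathcal P$ for some $j$ and some small $t_0\ne0$. By Step 1, for every $l\ge j$ there is $t_l$ as close as we like to $t_0$ with $G^l\psi^u(t_l)\in\mathcal P$. Taking $l=nN-1$ shows that $\psi^u$ is unbounded near the points $\Lambda^nt_l$, which tend to infinity.

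*Step 3: a connection would make it bounded.* Suppose there is a common germ, and glue $\Omega^u$ to $\Omega^s$ along all common germs. By the identity theorem the result is Hausdorff, so it is a connected Riemann surface.

We use two classical facts [1]. The complement of a parabolic open subset of a connected Riemann surface is polar. Closed polar sets are removable for bounded holomorphic functions.

Since $\Omega^s$ is parabolic, the gluing map $\chi=(\psi^s)^{-1}\circ\psi^u$ is defined and injective off a closed polar subset of the sphere. Near each point of that subset $\chi$ omits an open set of values, so it extends meromorphically. It is therefore a Möbius transformation. It conjugates $t\mapsto\Lambda t$ to a linear contraction, so $\chi(\infty)=0$. Then $\psi^u=\psi^s\circ\chi$ is bounded near $\infty$, contradicting Step 2. ∎

## 7. Application to ABC flows

**Proposition 7.1.** *Let $(a_1,d_1)$ be an interior point of $\mathcal T$ at which $\alpha=p/q$ is admissible. There are real parameters arbitrarily close to it for which the flow has a horseshoe arbitrarily close to $\Gamma$.*

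The proof occupies Sections 7.1–7.3.

### 7.1 From the real parameter to $A=0$

The functions $d,A,\tau,\beta$ are analytic along the curve of Proposition 4.2. At $a=0$ the quantities $d$, $A/a$, $\tau$ and $\beta$ are nonzero on both branches, by Propositions 4.1 and 5.2. So their zeros are isolated. We move $a_1$ slightly along the real curve and make small complex detours. This gives a path from $a_1$ to $0$ on which none of them vanishes.

Since $\partial_d\alpha\ne0$ and $\tau\ne0$, the equation $N'(I_*)=p/q$ makes $(a,I_*)$ local coordinates near the path. Fix a small $\varepsilon>0$ and start at $I_*=\varepsilon$. Follow the path with $|I_*|=\varepsilon$, turning $I_*$ so that the argument of $\tau\beta A^pI_*^{q/2}$ stays constant.

The Hamiltonian (5.2) has the form (3.2) with $b=2\beta A^pI^{q/2}$. Since $q\ge5$, the remainder in (3.1) is $O(\varepsilon^{1/4})$. This bound is uniform as $A\to0$, because $A^p$ multiplies both $b$ and the error in (5.2). We obtain a continuous family of charts, of which the first is real.

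If the first chart is not unsplit, then $\Delta\not\equiv0$ for some real parameters arbitrarily close to it, and Lemma 3.4 gives a horseshoe within $O(\sqrt\varepsilon)$ of $\Gamma$. We therefore **assume that it is unsplit** and seek a contradiction.

By Lemma 3.3, the charts remain unsplit as $A\to0$. Once $A$ is small we can also move $I_*$ freely on the circle $|I_*|=\varepsilon$, turning $A$ to keep $\delta>0$.

### 7.2 Along the integrable family

We next enlarge the resonant circle of the system $A=0$. We no longer normalize $B+C$. Use Jacobi's elliptic functions of modulus $k$, with the usual $k',K,K'$. By the addition theorem,
$$e^{ix}=\frac{\operatorname{dn}(t-\sigma)\operatorname{dn}(t+\sigma)}{k'},\qquad e^{iy}=\frac{\operatorname{dn}(t-\sigma)}{\operatorname{dn}(t+\sigma)} \tag{7.1}$$
solves (2.1) with $A=0$, $C=2\operatorname{cs}2\sigma$ and $B=4k'/C$. For $|\operatorname{Im}\sigma|<K'$ this solution is regular for real $t$, reversible, and of period $2K$. Evaluating at $t=\sigma$, where $\dot x+\dot y=0$, shows that $h=H$ satisfies
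$$h^2=B^2+C^2+4(1+k'^2).$$

The frequency in $z$ is $p/q$ when $h=\pi q/(pK)$. For $0<k<1$ we accordingly set
$$B\pm C=\sqrt{h^2-4(1\mp k')^2},\qquad h=\frac{\pi q}{pK},$$
with both roots in $[0,\infty)\cup i[0,\infty)$. Then $\operatorname{Re}C\ge0$ and $C\ne0$.

The function $\operatorname{cs}$ maps the rectangle $(0,K)\times(-K',K')$ conformally onto the right half-plane. So $\sigma$ can be chosen continuously with $|\operatorname{Im}\sigma|\le K'/2$, and the loop (7.1) never meets a singularity. The functions $(1\pm k')K$ have positive derivatives, so each radicand has at most one zero, and it is simple. A small detour in $k$, on the appropriate side, passes it analytically.

As $k\to0$ the loop shrinks to the origin and $BC/(B+C)^2\to p^2/q^2$. After exchanging $B$ and $C$ throughout if necessary, the loops with small $k$ are thus resonant circles of Section 7.1, with $\varphi=\pi t/K$ modulo $\pi$. There the chart given by (5.1) is close to the one given by (5.2).

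In particular, $N''$ and $\hat b$ do not vanish identically along our curve, and further detours avoid their zeros. On any compact part of the path, for $\kappa$ small enough, (5.1) gives charts with remainder $O(A)$ once we turn $A$ to keep $\delta>0$.

By Lemma 3.3 these charts are unsplit, for real $k$ arbitrarily close to $1$ and all small $A$ on a suitable ray.

### 7.3 Passing to the limit

As $k\to1$, $B$ and $C$ are purely imaginary, with $B\to2i$ and $C\sim-2ik'$. Divide the parameters by $B$, and write
$$(A,B,C)=(g/L^2,\,1,\,-c),\qquad L=2\log(1/c),\qquad P=iLH.$$
Here $c>0$ tends to $0$. As $L\sim2K$, the value of $P$ on the resonant loop tends to $\pi q/p$.

The point $2\sigma$ now lies on the top side of the rectangle, where $\operatorname{cs}(s+iK')=-i\operatorname{dn}s$. Slide it to the corner $K+iK'$. This keeps $c$ and $H$ small, and at the corner (7.1) has $x$ real and $y=iY$ imaginary. Our loop is therefore a deformation of the oval $\cos x=c\cosh Y$, traversed once.

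Let $\mathcal G_L$ be the return map to $y=0$ along this oval, in the coordinates $(z,P)$. It is graded in $g$.

**Lemma 7.2.** *There is $g_0>0$ such that, for large $L$, $\mathcal G_L$ is holomorphic for $|g|\le g_0$, $|\operatorname{Im}z|\le1$, $|P-\pi q/p|\le1$. Up to the sign of $g$, it converges uniformly there to*
$$\mathcal G_\infty=\Phi_{-g}^{1/2}\circ\Phi_g^1\circ\Phi_{-g}^{1/2}.$$

*Proof.* In the time $s=-it$, equations (2.1) give
$$\frac{dY}{ds}=\sin x+\frac g{L^2}\cos z,\qquad \frac{dz}{ds}=\frac PL,\qquad \frac{dP}{ds}=\frac gL\left(\sin x\sin z-ic\sinh Y\cos z\right),$$
where $\cos x=c\cosh Y-iP/L$.

Near the two ends of the oval, where $c\cosh Y\ge\frac14$, translate $Y$ by $\mp L/2$. The field then converges on compact sets, so the transit time is bounded. Hence $z$ and $P$ change by $O(1/L)$ there.

On the three remaining arcs keep $Y$ real, and let $T$ be the distance travelled in $Y$, divided by $L$. Then
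$$\frac{dz}{dT}=P+O(e_L),\qquad \frac{dP}{dT}=\pm g\sin z+O(e_L),\qquad e_L=\frac1L+c\cosh Y,$$
where $\sin x$ is close to $\pm1$. The signs alternate, the lengths of the arcs tend to $\frac12,1,\frac12$, and $\int e_L\,dT=O(1/L)$. Gronwall's inequality concludes. ∎

For fixed $L$, the return map of (5.1) to $\varphi=0$ is a normal form (6.1) of $\mathcal G_L$. It has $\Xi\equiv P$, and its resonant term is $b_L\sin pz$ for some $b_L$. The normal forms produced by the procedure of Section 6.1 therefore have the same properties, and they converge to that of $\mathcal G_\infty$.

The map $\mathcal G_\infty$ is conjugate to $G^2$ by $\Phi_{-g}^{1/2}$, which only multiplies $b_\pm$ by nonzero constants. So $\omega'_L\to2$ and, by Proposition 6.1, $b_L\to b_\infty\ne0$.

Put $\theta=-pz$, shifted by $\pi$ if it was shifted before. Let $v$ be the deviation of $P$ from its resonant value, divided by a suitable constant times $g^{p/2}$. Then
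$$\mathcal G_L^{\,p}=\mathrm{id}+\delta\left[(v,\sin\theta)+O(g)\right],\qquad \delta^2=c_Lg^p,\qquad c_L\to c_\infty\ne0,$$
uniformly in $L$. These are charts for $0<|g|\le g_1$ on the rays where $\delta>0$, with $g_1$ independent of $L$.

By (6.2), for very small $g$ they are close to the charts of Section 7.2. So on one of the rays they are unsplit, all the way to $|g|=g_1$.

Let $L\to\infty$ along a subsequence on which the rays and charts converge. By Lemma 3.1, $\Delta\equiv0$ for $\mathcal G_\infty^{\,p}$ at some $g\ne0$. Then $G^{2p}$ has a saddle connection, contrary to Proposition 6.2. This proves Proposition 7.1. ∎

### 7.4 Proof of Theorems 1.1 and 1.2

Let $O_n$ be the set of interior points of $\mathcal T$ for which $\alpha\ne\frac12$ and a horseshoe lies in the open $1/n$-neighbourhood of $\Gamma$. It is open because horseshoes persist. The function $\alpha$ is analytic and nonconstant, so the points where it is admissible are dense. By Proposition 7.1, $O_n$ is dense.

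The analytic map $(a,d)\mapsto(A,B)$ has nonzero Jacobian at $a=0$. Its critical values have measure zero, and elsewhere it is a local diffeomorphism. So it maps the compact nowhere dense set $\mathcal T\setminus O_n$ to a compact nowhere dense set.

By Proposition 4.1(3), every normalized triple outside these countably many images comes from $\bigcap_nO_n$. For such a triple $\Gamma$ is elliptic, since $0<\alpha<1$ and $\alpha\neq\frac12$. With the symmetries of Section 2, this proves Theorem 1.2.

Near $\Gamma$, the coordinates $x$ and $y$ are bounded and $\dot z>0.8$. So the horseshoes consist of ballistic spiral orbits. This property persists under small changes of the parameters, and Theorem 1.1 follows. ∎

## Appendix

We prove Proposition 4.1. We write $\langle f\rangle$ for the mean over $z$, and $\|f\|=\langle|f|^2\rangle^{1/2}$, with the Hermitian norm for vectors.

We use the Earle–Hamilton theorem [9]: a holomorphic map of an open ball in a complex Banach space into a smaller concentric ball has a unique fixed point. That point is the limit of the iterates, so it is holomorphic in any parameters.

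**The equations.** Put
$$\xi=\sin x,\quad \eta=\sin y,\quad c_1=\cos x,\quad c_2=\cos y,\quad \ell=\log(c_2/c_1),\quad \Pi=c_1c_2.$$
With $B+C=1$, system (2.2) reads
$$\xi'+C(e^\ell-1)\xi'+C\eta=A\sin z,\qquad \eta'+B(e^{-\ell}-1)\eta'-B\xi=A\cos z.$$
Let $B_0=(1+d)/2$ and $C_0=(1-d)/2$. We look for
$$\xi=X(-\cos z+C_0\chi_1),\qquad \eta=Y(\sin z+B_0\chi_2),$$
where $\chi$ has mean zero, and $\chi_1'=\sum f_n\sin nz$, $\chi_2'=\sum g_n\cos nz$ over odd $n\ge3$. Expand
$$(e^\ell-1)(\sin z+C_0\chi_1')=\sum N_n\sin nz,\qquad (e^{-\ell}-1)(\cos z+B_0\chi_2')=\sum M_n\cos nz.$$
Define $e^{2u}=(1+N_1)/(1+M_1)$ and $v=\tanh u$. The equations for $n=1$ are solved by
$$B=B_0\frac{1+v}{1+dv},\qquad C=C_0\frac{1-v}{1+dv},\qquad A=BX+CY+CX(1+N_1). \tag{A.1}$$
The remaining equations form a fixed point problem for $\chi$:
$$\begin{pmatrix}1&C/n\\ B/n&1\end{pmatrix}\begin{pmatrix}f_n\\ g_n\end{pmatrix}=-\frac1{1+dv}\begin{pmatrix}(1-v)N_n\\ (1+v)M_n\end{pmatrix}. \tag{A.2}$$

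**Bounds on $\ell$.** On $\mathcal D_\lambda$ we have
$$|X|^2,|Y|^2\le0.276\lambda,\quad |XY|\le0.1535\lambda,\quad |B_0|,|C_0|\le0.75/\lambda,\quad |XC_0|^2=|YB_0|^2\le0.048\lambda.$$
We work in the ball $\|\chi'\|<0.16\lambda$. There $\|\chi\|\le0.0534\lambda$ and, by Cauchy–Schwarz, $\sup|\chi|\le0.11\lambda$.

Let $r=|\xi|^2+|\eta|^2$. For $\chi=0$ we have $\|r\|\le0.1763\lambda$. The changes in $\xi^2$ and $\eta^2$ caused by $\chi$ have moduli whose sum has norm at most $0.0126\lambda$. By orthogonality, they affect means only quadratically. Hence
$$\sup r\le0.302\lambda,\qquad \langle r\rangle\le0.154\lambda,\qquad \|r\|\le0.189\lambda.$$

In this range $|\log c_1+\xi^2/2|\le0.316|\xi|^4$ and $|1-c_1|\le0.545|\xi|^2$, and likewise for $c_2$. Put
$$\ell_0=\tfrac14(X^2-Y^2)+\tfrac14(X^2+Y^2)\cos2z,\qquad \bar\ell=\langle\ell\rangle,\qquad \tilde\ell=\ell-\bar\ell.$$
We obtain
$$\sup|\ell|\le0.18\lambda,\qquad \|\ell-\ell_0\|\le0.0245\lambda,\qquad |\bar\ell-a^2d/4|\le0.0115\lambda,$$
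and therefore
$$|\bar\ell|\le0.073\lambda,\qquad \|\tilde\ell\|\le0.079\lambda,\qquad \|\ell\|\le0.108\lambda.$$

**Bounds on the parameters.** Both $(1+N_1)e^{-\bar\ell}$ and $(1+M_1)e^{\bar\ell}$ equal $1-\langle\tilde\ell\cos2z\rangle$, up to two errors whose moduli sum to at most
$$2\left(0.545\cdot0.079^2+1.14\cdot0.079\cdot0.12\right)\lambda\le0.0285\lambda.$$
In particular both lie within $0.0844$ of $1$. Taking logarithms gives
$$|u-\bar\ell|\le0.016\lambda,\qquad |u|\le0.089\lambda,\qquad |v|\le0.09\lambda.$$
With $\mu=B-C$ and $\nu=BC$, (A.1) yields
$$\left|\frac{1\pm v}{1+dv}\right|\le1.142,\quad |\mu|\le\frac{0.62}\lambda,\quad |B|,|C|\le\min\left(1.06,\frac{0.81}\lambda\right),\quad |\nu|\le0.346.$$

**The fixed point.** The harmonics $n\ge3$ of $\ell_0\cdot(\sin z,-\cos z)$ have norm at most $0.0384\lambda$. So those of $(N,M)$ have norm at most
$$\left(0.0384+0.0245+0.532\cdot0.18\cdot0.108+0.1973\cdot0.12\right)\lambda\le0.097\lambda.$$
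Solving (A.2) multiplies this by at most
$$1.142\,\frac{1+1.06/3}{1-0.346/9}\le1.61.$$
As $1.61\cdot0.097<0.157$, the ball is mapped into a smaller one. This remains true near $\mathcal D_\lambda$, and gives $\Gamma$, with $\chi=O(a^2)$. Uniqueness gives reality, independence of $\lambda$, and the symmetry $d\mapsto-d$. This proves part 1.

**The variational equation.** Use the variables $Z_1=\sqrt B\,c_1^{-C}\delta\xi$ and $Z_2=\sqrt C\,c_2^{-B}\delta\eta$. Apart from a scalar term, which is odd in $z$ and does not affect the exponents, the variational equation is
$$Z'=\sqrt\nu\begin{pmatrix}-Q&-S+D\\ S+D&Q\end{pmatrix}Z.$$
Its coefficients are $\pi$-periodic:
$$S=W\cosh j-\frac{\Pi^{-C}\xi'\eta-\Pi^{-B}\xi\eta'}{2H},\qquad D=-W\sinh j+\frac{\Pi^{-C}\xi'\eta+\Pi^{-B}\xi\eta'}{2H},$$
$$W=\frac1{\cosh\frac\ell2-\mu\sinh\frac\ell2},\qquad j=\frac\mu2\log\Pi,\qquad Q=\sqrt\nu\,\frac{c_1-c_2}{2H}\,(\log\Pi)'.$$

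Let $\rho=0.6r/\lambda$, so that $|\ell|,|\log\Pi|\le\lambda\rho$ and
$$\sup\rho\le0.1812,\qquad \langle\rho\rangle\le0.0924,\qquad \|\rho\|\le0.1134,\qquad |1-H|\le0.74\rho.$$
Majorizing the power series gives
$$|W\cosh j-1-\mu\ell/2|\le0.3\rho^2,\qquad |W\sinh j|\le0.331\rho,$$
$$|\Pi^{-B}/H-1|,\ |\Pi^{-C}/H-1|\le\frac{e^{0.81\rho}}{1-0.74\rho}-1\le1.87\rho.$$
From the ansatz,
$$|\xi'\eta-XY\sin^2z|+|\xi\eta'+XY\cos^2z|\le|XY|\,w,\qquad \|w\|\le0.166.$$
By orthogonality, $|\langle\xi'\eta-\xi\eta'\rangle-XY|\le0.003|XY|$.

Replacing $\Pi^{-B}/H$ and $\Pi^{-C}/H$ by $1$ changes $S$ and $D$ by at most $0.07675\cdot1.87\rho(1+w)$. This function has mean at most $0.016$ and norm at most $0.021$. Consequently
$$\left|\langle S\rangle-1-\tfrac12\mu\bar\ell+\tfrac12XY\right|\le0.021,\qquad \|S-1\|\le0.152,\qquad \|D\|\le0.126.$$
Also $|(c_1-c_2)/H|\le0.191$ and $\|(\log\Pi)'\|\le0.311$, so $\|Q\|\le0.018$. As $D$ is even and $Q$ is odd, $\|D\pm iQ\|\le0.128$.

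**The Floquet exponent.** The ratio $m=(Z_1-iZ_2)/(Z_1+iZ_2)$ satisfies
$$m'+2i\sqrt\nu\,m=-i\sqrt\nu\left[2(S-1)m+(D-iQ)+(D+iQ)m^2\right].$$
A $\pi$-periodic solution gives $\alpha=\sqrt\nu\,\langle S+(D+iQ)m\rangle$.

Inverting the left side applies the Fourier multipliers $-\sqrt\nu/(2(n+\sqrt\nu))$, $n\in\mathbb Z$, to the bracket. Since $|\sqrt\nu|\le0.589$, their supremum is at most $0.72$, and their $\ell^2$ norm is at most
$$\frac{0.589\pi}{2\sin(0.589\pi)}\le0.97.$$
If $\sup|m|<0.19$, the bracket has norm at most $0.191$, and $0.97\cdot0.191<0.186$. So there is a periodic solution, and
$$|\langle(D+iQ)m\rangle|\le0.128\cdot0.72\cdot0.191\le0.018.$$
Thus $|\alpha/\sqrt\nu-1|\le0.139$, and passing to the logarithm costs at most $0.011$:
$$\left|\log(\alpha/\sqrt\nu)-\tfrac12\mu\bar\ell+\tfrac12XY\right|\le0.050.$$

By (A.1),
$$\log\frac{2\sqrt\nu}{\sqrt{1-d^2}}=-\int_0^u\frac{d+\tanh t}{1+d\tanh t}\,dt.$$
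The trapezoid rule gives the value $-(d+\mu)u/2$, with error below $0.0002$. Finally,
$$\frac{\mu\bar\ell}2-\frac{XY}2-\frac{(d+\mu)u}2=-\frac{a^2}8-\frac d2\left(\bar\ell-\frac{a^2d}4\right)-\frac{d+\mu}2(u-\bar\ell).$$
The last two terms contribute at most $0.25\cdot0.0115+0.56\cdot0.016<0.012$. Hence $|E|\le0.063$.

Every discarded term is $O(a^4)$, because $\chi$, $\ell$ and $m$ are $O(a^2)$. The construction depends on $a$ only through $a^2$, and evenness in $d$ follows from part 1. This proves part 2.

On $\mathcal T$, for $d<1$, the $\pi$-periodic system is real, so $\cos\pi\alpha$ is real. Since $0<\operatorname{Re}\alpha<1$, $\alpha$ is real.

**Covering the real parameters.** Write the points of $\mathcal T$ as $a=1.4\,sC_0$ with $(s,d)\in[0,1]^2$. By (A.1),
$$A/C=1.4\,s\left[B_0^2e^{2u}+C_0^2+B_0C_0(1+N_1)\right],$$
which is continuous on the square.

The quantity $u-a^2d/4$ is $O(a^4)$ and is bounded by $0.0275$ on $\mathcal D_\lambda$. So (4.1) and the Schwarz lemma give $u\ge-0.0176$ on $\mathcal T$, and $e^{2u}\ge0.965$. Also $1+N_1\ge0.9156\,e^{-0.0115}\ge0.905$. At $s=1$ we therefore have
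$$A/C\ge0.35\left(2.87-0.07d+1.06d^2\right)>1,$$
while $A/C=0$ at $s=0$. Moreover $B=\frac12$ at $d=0$, and $B=1$ at $d=1$. The Poincaré–Miranda theorem gives part 3. ∎
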